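\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Periodic H\"older media in $\R^4$]{Absolute continuity for periodic isotropic media with H\"older coefficients in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the periodic operator $-\dv(\gamma\nabla)$ in $\R^4$ has purely absolutely continuous spectrum whenever the positive scalar coefficient $\gamma$ is H\"older continuous of order $\alpha>\frac{56}{57}$. For matrix coefficients this is known to fail at every order $\alpha<1$. The proof complexifies the quasimomentum along a long random lattice vector, and combines decoupling and bilinear restriction estimates for the sphere with a Hilbert--Schmidt bound. We also treat Schr\"odinger operators whose potential is the divergence of a bounded periodic vector field.
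\end{abstract}

\maketitle

\section{Introduction}

A perfectly periodic medium is not expected to trap waves. Floquet theory describes the spectrum of such a medium by band functions of the quasimomentum, and a trapped wave corresponds to a band that is flat. Flatness persists when the quasimomentum becomes complex. For a large imaginary part, it can only be sustained by interactions among the lattice frequencies that lie near a large sphere of codimension two. This ties the spectral problem to Fourier restriction theory.

Fix a lattice $\Gamma\subset\R^n$, and let $\gamma,\rho,V$ be real, bounded, measurable, $\Gamma$-periodic functions, with $\gamma$ and $\rho$ bounded below by a positive constant. The quadratic form $\int\gamma|\nabla u|^2+V|u|^2$ on $H^1(\R^n)$ defines the self-adjoint operator
\begin{equation}\label{eq:L}
\mathcal L=\rho^{-1}\bigl(-\dv(\gamma\nabla)+V\bigr)\qquad\text{in }L^2(\R^n,\rho\,dx).
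\end{equation}
Absolute continuity of the spectrum is a long-standing question for periodic elliptic operators of second order; see Section 6 and Conjecture 6.13 of \cite{Kuc16}. If $\gamma$ is allowed to be a matrix, it fails just below Lipschitz regularity. Indeed, for $n\ge3$, Filonov \cite{Fil01} constructed coefficients that are H\"older continuous of every order less than one and admit a compactly supported eigenfunction. This leaves the isotropic case.

\begin{problem}\label{prob}
Let $n\geq 3$. Is there an $\alpha<1$ such that $\mathcal L$ has purely absolutely continuous spectrum for every scalar $\gamma\in C^\alpha(\R^n)$?
\end{problem}

The method of complex quasimomenta is due to Thomas \cite{Tho73}, who treated $-\Delta+V$ in $\R^3$. It was extended to magnetic potentials by Sobolev \cite{Sob99}, and to sufficiently smooth scalar metrics by Birman and Suslina \cite{BS00}. Shen \cite{She01} reached the critical class $V\in L^{n/2}_{\mathrm{loc}}$, and Danilov \cite{Dan10} obtained further classes of potentials for $n=3,4$. Such results apply to \eqref{eq:L} through the potential $\gamma^{-1/2}\Delta\gamma^{1/2}$, which involves two derivatives of $\gamma$. Shen and Zhao \cite{SZ08} studied $\dv(\gamma\nabla)$ by means of uniform Sobolev inequalities on the torus. For measurable coefficients, Armstrong, Kuusi and Smart \cite{AKS23} excluded eigenvalues near the bottom of the spectrum.

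Recently, Liu \cite{Liu26} proved strong unique continuation for the conductivity equation with scalar $C^{1/2}$ coefficients in every dimension, and uniqueness in the three-dimensional Calder\'on problem for H\"older exponents above $0.8146\ldots$. Unique continuation does not rule out flat bands, since their eigenfunctions need not have compact support. To our knowledge, every earlier theorem that gives absolute continuity at all energies for a full regularity class of scalar coefficients in $\R^4$ requires at least one derivative.

We solve Problem~\ref{prob} in dimension four.

\begin{theorem}\label{thm:main}
Let $n=4$, and suppose that $\gamma\in C^\alpha(\R^4)$ for some $\alpha>\frac{56}{57}$. Then the spectrum of $\mathcal L$ is purely absolutely continuous.
\end{theorem}

No smallness or symmetry is assumed, and $\rho,V$ are only bounded and measurable. In particular, the theorem covers all Lipschitz $\gamma$.

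Our proof uses several ideas from the Calder\'on problem. We smooth the coefficient at a scale tied to the complex frequency, as in Brown \cite{Bro96}. We use the weighted norms and the averaging principle of Haberman and Tataru \cite{HT13}, and the averaging over directions of Haberman \cite{Hab15}. The application of bilinear restriction estimates to these norms, through a Whitney decomposition, is due to Ham, Kwon and Lee \cite{HKL21} and to Ponce-Vanegas \cite{Pon21}.

The additional difficulty in the periodic problem is that of small denominators. In the Calder\'on problem, compact support blurs frequencies at the unit scale, so nothing is lost very close to the characteristic sphere. On the torus, Thomas keeps the frequencies at unit distance from this sphere by using one fixed lattice direction, but then there are no directions to average over. For a generic direction in $\R^4$, some frequencies should come within distance about $R^{-1}$ of the sphere of radius $R$, and then even a constant potential is not a small perturbation. We take the direction of a random lattice vector of length $R^{17/19}$. This leaves a gap of size $R^{-17/19}$ and retains most of the gain from averaging. The frequencies between this gap and the unit scale are controlled by $\ell^2$-decoupling \cite{BD15} and a lattice point count, a combination also used for thin spherical shells in \cite{Hic20,GM22}.

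The same estimate applies to singular potentials. For a bounded vector field $F$, the potential $\dv F$ is understood through the form $-\int F\cdot\nabla|u|^2$.

\begin{corollary}\label{cor:potential}
Let $F:\R^4\to\R^4$ and $V:\R^4\to\R$ be bounded, measurable and $\Gamma$-periodic. Then $-\Delta+\dv F+V$ has purely absolutely continuous spectrum.
\end{corollary}

In Section~\ref{sec:sharp} we show that $\frac{56}{57}$ is the best exponent that our four estimates can give. We do not claim that it is the true threshold, and we do not settle Problem~\ref{prob} for $n\ge5$.

\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item $R$ is a large parameter. The relation $A\lesssim B$ means $A\le CB$, where $C$ may depend on the lattice, the coefficients and the spectral parameter, but not on $R$, on dyadic scales or on the random choices made below. We write $A\sim B$ when $A\lesssim B\lesssim A$;
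\item $A\lessapprox B$ stands for $A\lesssim_\varepsilon R^\varepsilon B$ for all $\varepsilon>0$;
\item $\T=\R^4/\Gamma$ carries its normalized measure, and $\|\cdot\|_p$ is the norm of $L^p(\T)$. The dual lattice is $\Gamma^*=\{\eta:\eta\cdot\Gamma\subset2\pi\mathbb Z\}$. For operators, $\|\cdot\|$ is the norm on $L^2(\T)$;
\item For $k\in\mathbb C^4$, we set $\nabla_k=\nabla+ik$, $\dv_k=\nabla_k\cdot{}$ and $\Delta_k=\dv_k\nabla_k$. The dot product is bilinear.
\end{itemize}

\section{Preliminaries}

We begin with the three results that we take from the literature. The first is the standard criterion for absolute continuity.

\begin{theorem}[Thomas's criterion; \cite{Tho73,Kuc93,FS06}, see also Section 6 of \cite{Kuc16}]\label{thm:thomas}
Let $\gamma,\rho,V$ be as in \eqref{eq:L}, and let $F$ be a real bounded periodic vector field. Suppose that for every $\lambda\in\R$ there is a $k\in\mathbb C^4$ for which
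\begin{equation}\label{eq:fibre}
-\dv_k(\gamma\nabla_ku)+\dv_k(Fu)-F\cdot\nabla_ku+(V-\lambda\rho)u=0
\end{equation}
has no nonzero solution $u\in H^1(\T)$. Then $\rho^{-1}(-\dv(\gamma\nabla)+\dv F+V)$ has purely absolutely continuous spectrum.
\end{theorem}

No smoothness is needed here. The criterion uses only that the Floquet fibres form an entire family with compact resolvent. This holds because their forms are closed, sectorial and polynomial in $k$, with common domain $H^1(\T)$.

\begin{theorem}[Decoupling, \cite{BD15}]\label{thm:dec}
Let $0<\mu\le\tau$, and let $\{\zeta_j\}$ be a $(\tau\mu)^{1/2}$-separated subset of the sphere $\tau\mathbb S^2\subset\R^3$. If $\widehat{G_j}$ is supported where $\bigl||\xi|-\tau\bigr|\lesssim\mu$ and $|\xi-\zeta_j|\lesssim(\tau\mu)^{1/2}$, then
\[
\Bigl\|\sum_jG_j\Bigr\|_{L^4(\R^3)}\lesssim_\varepsilon\Bigl(\frac\tau\mu\Bigr)^\varepsilon\Bigl(\sum_j\|G_j\|_{L^4(\R^3)}^2\Bigr)^{\frac12}.
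\]
\end{theorem}

\begin{theorem}[Bilinear restriction, \cite{Tao03,Lee06,TVV98}]\label{thm:bil}
Let $2<p<\frac52$, and let $p'$ be the conjugate exponent. Let $C,C'\subset\mathbb S^2$ have diameter $\lesssim\theta$, and suppose that $\dist(C,C'\cup(-C'))\sim\theta$. If $g,g'$ are supported in $C,C'$, respectively, then
\[
\bigl\|\widehat{g\,dS}\;\widehat{g'\,dS}\bigr\|_{L^{p'}(\R^3)}\lesssim_p\theta^{\frac4p-2}\|g\|_{L^2(\mathbb S^2)}\|g'\|_{L^2(\mathbb S^2)}.
\]
\end{theorem}

The case $\theta\sim1$ is Tao's theorem, in the form given for general surfaces by Lee. The dependence on $\theta$ comes from the parabolic rescaling of \cite{TVV98}. Nearly antipodal sets reduce to nearby ones by conjugating the second factor.

Next, we describe the quasimomentum. From now on,
\[
\beta=\frac1{57},\qquad\sigma=6\beta,\qquad h=R^{1-\sigma}.
\]

\begin{definition}[Random quasimomentum]
Choose, independently and uniformly, a vector $w\in\Gamma$ with $\frac h2\le|w|\le h$, a number $\tau\in[R,2R]$, and a point $\kappa$ in a fundamental domain of $\Gamma^*$. Set
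\[
e=\frac w{|w|},\qquad k=\kappa+i\tau e,\qquad\Lambda=\Gamma^*+\kappa.
\]
\end{definition}

We label the character $e^{i\eta\cdot x}$ of $\T$ by the \emph{frequency} $\xi=\eta+\kappa\in\Lambda$. Functions of $\xi$ then act as Fourier multipliers on $L^2(\T)$, and $\nabla_k$ has symbol $i(\xi+i\tau e)$. We write $\xi'$ for the projection of $\xi$ onto $e^\perp$.

\begin{definition}[Modulation]
Let $\Sigma=\{\xi\in e^\perp:|\xi|=\tau\}$. We define
\[
d(\xi)=\dist(\xi,\Sigma),\qquad m(\xi)=\min\{d(\xi),R\},\qquad\langle\xi\rangle=(|\xi|^2+\tau^2)^{\frac12}.
\]
For a bounded periodic function $c$, regarded as a multiplication operator, we set
\[
K(c)=\bigl\|m^{-\frac12}\,c\,m^{-\frac12}\bigr\|.
\]
\end{definition}

\begin{lemma}[Gap and separation]\label{lem:event}
For $\eta\in\Gamma^*\setminus\{0\}$ and $\nu>0$,
\begin{equation}\label{eq:slab}
\Prob(|e\cdot\eta|\le\nu)\lesssim\frac\nu{|\eta|}+\frac1h.
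\end{equation}
Moreover, there is an event $\Omega$ with $\Prob(\Omega)\ge\frac25$ on which the following hold:
\begin{enumerate}
\item[(i)] $d(\xi)\ge h^{-1}$ for all $\xi\in\Lambda$. In particular, $K(c)\le h\|c\|_\infty$;
\item[(ii)] For each $\mu\ge h^{-1}$, the set $\{\xi\in\Lambda:d(\xi)\le\mu\}$ is $\gtrsim\mu^{-1/4}$-separated.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|e\cdot\eta|\le\nu$, then $w$ lies within distance $h\nu/|\eta|$ of $\eta^\perp$. There are $O(h^3(1+h\nu/|\eta|))$ such vectors among the $\sim h^4$ choices, which gives \eqref{eq:slab}.

Given $w$, the number $w\cdot\kappa$ is uniformly distributed modulo $2\pi$. With probability $\frac12$, its distance from $2\pi\mathbb Z$ is at least $\frac\pi2$. In that case $d(\xi)\ge|e\cdot\xi|\ge\frac\pi{2h}$ for all $\xi\in\Lambda$, and (i) holds.

Let $c_0>0$ be a small constant. By \eqref{eq:slab}, the probability that $|e\cdot\eta|\le c_0|\eta|^{-4}$ for some $\eta\in\Gamma^*$ with $0<|\eta|\le c_0h^{1/4}$ is
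\[
\lesssim\sum_{0<|\eta|\le c_0h^{1/4}}\bigl(c_0|\eta|^{-5}+h^{-1}\bigr)\lesssim c_0.
\]
Choose $c_0$ so that this probability is at most $\frac1{10}$, and exclude this event. A difference $\eta\neq0$ of two frequencies with $d\le\mu$ satisfies $|e\cdot\eta|\le2\mu$. Hence either $|\eta|>c_0h^{1/4}\ge c_0\mu^{-1/4}$, or $c_0|\eta|^{-4}<2\mu$. This proves (ii).
\end{proof}

The next lemma explains the role of $K$. Put $D_0=I$ and $D_j=R^{-1}(\partial_j+ik_j)$ for $1\le j\le4$.

\begin{lemma}[Injectivity]\label{lem:inj}
There is an absolute constant $c_1>0$ such that the following holds on $\Omega$. If $c_{ij}\in L^\infty(\T)$ satisfy $\sum_{i,j}K(c_{ij})\le c_1$, and $v\in H^1(\T)$ solves
\begin{equation}\label{eq:normal}
-\Delta_kv=R\sum_{i,j=0}^4D_i(c_{ij}D_jv),
\end{equation}
then $v=0$.
\end{lemma}

\begin{proof}
The symbol of $-\Delta_k$ factors as
\[
(e\cdot\xi+i\tau)^2+|\xi'|^2=\bigl(e\cdot\xi+i(\tau-|\xi'|)\bigr)\bigl(e\cdot\xi+i(\tau+|\xi'|)\bigr).
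\]
The first factor has modulus $d(\xi)$, and the second has modulus $\sim\langle\xi\rangle\sim R+d(\xi)$. Thus the symbol has modulus $\sim R^{-1}m\langle\xi\rangle^2$.

Let $Z=R^{-1}m^{1/2}\langle\xi\rangle v\in L^2(\T)$, and apply $m^{-1/2}\langle\xi\rangle^{-1}$ to \eqref{eq:normal}. The left-hand side then has norm $\sim\|Z\|_2$. Each term on the right becomes
\[
\bigl(R\langle\xi\rangle^{-1}D_i\bigr)\bigl(m^{-\frac12}c_{ij}m^{-\frac12}\bigr)\bigl(m^{\frac12}D_jv\bigr).
\]
The symbols of the $D_i$ are bounded by $R^{-1}\langle\xi\rangle$, so this has norm at most $K(c_{ij})\|Z\|_2$. Hence $\|Z\|_2\lesssim c_1\|Z\|_2$, and $Z=0$ if $c_1$ is small.
\end{proof}

Finally, we single out the coefficients for which averaging gives a gain.

\begin{definition}[Admissible coefficient]
A periodic function $c$, independent of $(w,\tau,\kappa)$, is admissible if $\|c\|_\infty\lesssim1$ and $c=R^{-1}\dv f$ for a periodic vector field $f$ with $\|f\|_\infty\lesssim1$.
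\end{definition}

For $\nu>0$, we use the abbreviations
\[
\bar\nu=\max\{\nu,R^\sigma\},\qquad\nu_*=\max\{\nu,1\}.
\]

\begin{lemma}\label{lem:adm}
\textup{(i)} If $\|c\|_\infty\lesssim1$ and $\widehat c(\eta)=0$ for $|\eta|\le R$, then $c$ is admissible.

\textup{(ii)} If $c$ is admissible, $\nu>0$ and $0<\theta\le1$, then
\begin{equation}\label{eq:energy}
\E\sum_{|e\cdot\eta|\lesssim\nu,\ |\eta|\lesssim\theta R}|\widehat c(\eta)|^2\lesssim\frac{\theta\bar\nu}R.
\end{equation}
\end{lemma}

\begin{proof}
For (i), take $f=R\nabla\Delta^{-1}c$. Its Littlewood--Paley piece at frequency $2^j\gtrsim R$ is bounded by $O(2^{-j}R)$, and these bounds sum to $O(1)$.

For (ii), note that $|\widehat c(\eta)|\le R^{-1}|\eta||\widehat f(\eta)|$. By \eqref{eq:slab}, the expectation is
\[
\lesssim\sum_{0<|\eta|\lesssim\theta R}\frac{|\eta|^2}{R^2}\Bigl(\frac\nu{|\eta|}+\frac{R^\sigma}R\Bigr)|\widehat f(\eta)|^2\lesssim\frac{\theta\bar\nu}R\|f\|_2^2.\qedhere
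\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Sharpness}

We first prove that admissible coefficients are small perturbations on average. We then bring \eqref{eq:fibre} to the form \eqref{eq:normal}.

\subsection{An averaged multiplier estimate}

\begin{theorem}\label{thm:multiplier}
If $c$ is admissible, then $\E[\mathbf 1_\Omega K(c)]\lessapprox R^{-\beta}$.
\end{theorem}

For dyadic $\mu\le R/100$, let $P_\mu$ be the projection onto the frequencies with $\frac\mu2<d\le\mu$, and let $P_{\le\mu}$ be the projection onto those with $d\le\mu$. On the frequencies not covered by any $P_\mu$ we have $m\sim R$. By Lemma~\ref{lem:event}(i), the blocks of $m^{-1/2}cm^{-1/2}$ that involve these frequencies have norm $\lesssim(h/R)^{1/2}=R^{-3\beta}$ on $\Omega$.

On $\Omega$, only $O(\log R)$ of the $P_\mu$ are nonzero. Taking adjoints replaces $c$ by its complex conjugate, which is also admissible. It therefore suffices to show that
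\begin{equation}\label{eq:goal}
N(\mu,\nu):=(\mu\nu)^{-\frac12}\,\E\bigl[\mathbf 1_\Omega\|P_\nu cP_\mu\|\bigr]\lessapprox R^{-\beta},\qquad h^{-1}\le\mu\le\nu\le\frac R{100}.
\end{equation}
The block $P_\nu cP_\mu$ depends only on those $\widehat c(\eta)$ with $|e\cdot\eta|\le2\nu$ and $|\eta|\le5R$. We bound it in four ways.

\subsubsection{The trivial estimate $T$}
Since $\|c\|_\infty\lesssim1$,
\begin{equation}\label{eq:T}
N(\mu,\nu)\lesssim(\mu\nu)^{-\frac12}=:T.
\end{equation}

\subsubsection{The Hilbert--Schmidt estimate $H$}
Let
\[
A_\eta=\{\xi\in\R^4:d(\xi)\le\mu,\ d(\xi+\eta)\le\nu\}.
\]
Bounding the operator norm by the Hilbert--Schmidt norm gives
\[
\|P_\nu cP_\mu\|^2\le\sum_{0<|\eta|\le5R}|\widehat c(\eta)|^2\,\#(\Lambda\cap A_\eta).
\]
The average of $\#(\Lambda\cap A_\eta)$ over $\kappa$ is a constant multiple of the volume $|A_\eta|$.

If $\xi\in A_\eta$ and $\zeta\in\Sigma$ is the point nearest to $\xi$, then $d(\zeta+\eta)\le2\nu$. Consequently,
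\[
|e\cdot\eta|\le2\nu,\qquad\bigl|2\zeta\cdot\eta'+|\eta'|^2\bigr|\lesssim R\nu.
\]
If $|\eta|\ge4\nu$, then $|\eta'|\sim|\eta|$, and the second condition confines $\zeta$ to a spherical zone of height $O(R\nu/|\eta|)$. Its area is $O(R^2\nu/|\eta|)$. This area bound is trivial if $|\eta|<4\nu$. The points $\xi$ with a given $\zeta$ lie in a normal disc of radius $\mu$, so
\[
|A_\eta|\lesssim\mu^2\,\frac{R^2\nu}{|\eta|}\,\mathbf 1_{\{|e\cdot\eta|\le2\nu\}}.
\]
Using \eqref{eq:slab} and $|\widehat c(\eta)|\le R^{-1}|\eta||\widehat f(\eta)|$, we obtain
\[
\E\|P_\nu cP_\mu\|^2\lesssim\mu^2\nu\sum_{|\eta|\le5R}\Bigl(\nu+\frac{|\eta|}h\Bigr)|\widehat f(\eta)|^2\lesssim\mu^2\nu\bar\nu.
\]
Therefore,
\begin{equation}\label{eq:H}
N(\mu,\nu)\lesssim(\mu\bar\nu)^{\frac12}=:H.
\end{equation}
Neither $T$ nor $H$ gives any saving when $\mu\nu\sim1$. The next two estimates cover this range.

\subsubsection{The decoupling estimate $D$}
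Suppose that $\mu\le1$. We claim that, on $\Omega$, every $u=P_\mu u$ satisfies
\begin{equation}\label{eq:L4}
\|u\|_4\lessapprox\bigl(1+R\mu^{\frac32}\bigr)^{\frac14}\|u\|_2.
\end{equation}
Take a maximal $(\tau\mu)^{1/2}$-separated set $\{\zeta_j\}\subset\Sigma$. Assign each frequency of $u$ to a nearest $\zeta_j$, and write $u=\sum_ju_j$ accordingly. Fix a Schwartz function $\psi$ on $\R^4$ such that $\widehat\psi$ is supported in the unit ball and $|\psi|\ge1$ on a fundamental domain of $\Gamma$.

For large $L$, the restrictions of $e^{i\kappa\cdot x}u_j(x)\psi(x/L)$ to each hyperplane $\{x\cdot e=t\}$ satisfy the hypotheses of Theorem~\ref{thm:dec}. We apply that theorem, take the $L^4$ norm in $t$ using Minkowski's inequality, divide by $L$, and let $L\to\infty$. Since $|u|$ and $|u_j|$ are periodic, this gives
\[
\|u\|_4\lessapprox\Bigl(\sum_j\|u_j\|_4^2\Bigr)^{\frac12}.
\]
The frequencies of $u_j$ lie in a box with two sides of length $O((R\mu)^{1/2})$ and two sides of length $O(\mu)$. By Lemma~\ref{lem:event}(ii), their number is $O(1+R\mu^{3/2})$. A trigonometric polynomial with $M$ frequencies satisfies
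\begin{equation}\label{eq:bern}
\|\cdot\|_q\le M^{\frac12-\frac1q}\|\cdot\|_2,\qquad 2\le q\le\infty.
\end{equation}
Applying this to each $u_j$ proves \eqref{eq:L4}.

Let $Q$ be a smooth Fourier multiplier adapted to the region $|e\cdot\eta|\le2\nu$, $|\eta|\le5R$, and equal to one on it. It is convolution with a measure of mass $O(1)$, so $\|Qc\|_\infty\lesssim1$. By \eqref{eq:energy}, we have $\E\|Qc\|_4^4\lesssim\E\|Qc\|_2^2\lesssim\bar\nu/R$. Since
\[
\|P_\nu(cu)\|_2=\|P_\nu((Qc)u)\|_2\le\|Qc\|_4\|u\|_4,
\]
we conclude that
\begin{equation}\label{eq:D}
N(\mu,\nu)\lessapprox(\mu\nu)^{-\frac12}\Bigl(\frac{\bar\nu}R+\bar\nu\mu^{\frac32}\Bigr)^{\frac14}=:D\qquad\text{if }\mu\le1.
\end{equation}

\subsubsection{The bilinear estimate $B$}
We prove that
\begin{equation}\label{eq:preB}
\E\|P_{\le\nu}cP_{\le\mu}\|\lessapprox R^{-\frac15}(\mu\nu)^{\frac12}(\mu\bar\nu)^{\frac25}\qquad\text{if }1\le\mu\le\nu\le R^{\frac12}.
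\end{equation}
Let $u=P_{\le\mu}u$ and $v=P_{\le\nu}v$. Identify $\mathbb S^2$ with the unit sphere of $e^\perp$. For $C\subset\mathbb S^2$, let $u_C$ be the part of $u$ whose frequencies satisfy $\xi'/|\xi'|\in C$, and define $v_C$ in the same way.

Fix a dyadic number $\theta_0\sim(\nu/R)^{1/2}$. Take a Whitney decomposition of $\mathbb S^2\times\mathbb S^2$ relative to $\{(\omega,\pm\omega)\}$, starting from a small constant scale and stopping at $\theta_0$. This is a partition into products $C\times C'$. Each product has a dyadic scale $\theta\ge\theta_0$, its factors have diameter $\lesssim\theta$, and it is of one of two kinds:
\begin{itemize}
\item \emph{separated}, meaning that $\dist(C,C'\cup(-C'))\sim\theta$;
\item \emph{terminal}, meaning that $\theta=\theta_0$ and $\dist(C,C'\cup(-C'))\lesssim\theta_0$.
\end{itemize}
At each scale, the sets $C$ have bounded overlap, and so do the sets $C'$. Hence
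\begin{equation}\label{eq:overlap}
\sum_{(C,C')\text{ of scale }\theta}\|u_C\|_2\|v_{C'}\|_2\lesssim\|u\|_2\|v\|_2.
\end{equation}
We estimate each $\int c\,u_C\overline{v_{C'}}$ by H\"older's inequality.

\smallskip
\noindent\emph{Step 1: the coefficient.} We construct multipliers $Q_{C,C'}$, independent of $u$ and $v$, such that $c$ may be replaced by $Q_{C,C'}c$ in this integral, and
\begin{equation}\label{eq:coefficient}
\E\max_{(C,C')\text{ of scale }\theta}\|Q_{C,C'}c\|_p\lesssim\theta^{1-\frac1p}\Bigl(\frac{\bar\nu}R\Bigr)^{\frac1p},\qquad2\le p\le3.
\end{equation}
The relevant $\eta$ are the differences between a frequency of $v_{C'}$ and a frequency of $u_C$. Note that $\nu\lesssim\theta^2R$.

Suppose first that $\dist(C,C')\lesssim\theta$. Then $|e\cdot\eta|\le2\nu$ and $|\eta|\lesssim\theta R$. For all these pairs we use a single smooth multiplier $Q$ adapted to this region. Since $Qc=R^{-1}\dv(Qf)$, Bernstein's inequality gives $\|Qc\|_\infty\lesssim\theta$. By \eqref{eq:energy}, $\E\|Qc\|_2^2\lesssim\theta\bar\nu/R$. The bound \eqref{eq:coefficient} for these pairs follows from $\|Qc\|_p^p\le\|Qc\|_\infty^{p-2}\|Qc\|_2^2$.

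In the remaining case, $\dist(C,-C')\lesssim\theta$. Fix $\omega\in C$. Then $\eta$ lies in a box centered at $-2\tau\omega$, with side $O(\nu)$ along $e$, side $O(\theta^2R)$ along $\omega$, and sides $O(\theta R)$ in the other two directions. Let $Q_{C,C'}$ be a smooth multiplier that equals one on this box and is supported in its double. Then $\|Q_{C,C'}c\|_\infty\lesssim1$. All the doubled boxes lie in the set
\[
|e\cdot\eta|\lesssim\nu,\qquad|\eta|\lesssim R,\qquad\bigl||\eta'|-2\tau\bigr|\lesssim\theta^2R.
\]
Given $w$ and $\eta$, the last condition holds with probability $O(\theta^2)$ in $\tau$. Thus \eqref{eq:energy} gives $\E\max\|Q_{C,C'}c\|_2^2\lesssim\theta^2\bar\nu/R$. Since $\frac2p\ge1-\frac1p$, this completes the proof of \eqref{eq:coefficient}.

\smallskip
\noindent\emph{Step 2: separated pairs.} Fix $2<p<\frac52$. Put $G=e^{i\kappa\cdot x}\psi u_C$ and $G'=e^{i\kappa\cdot x}\psi v_{C'}$, and let $G_t,G'_t$ be their restrictions to $\{x\cdot e=t\}$. The Fourier transform of $G_t$ is supported in the $O(\mu)$-neighborhood of $\tau C$. This neighborhood is covered by translates of a slightly larger piece of the sphere, along a fixed transversal direction and by distances $O(\mu)$. The same holds for $G_t'$ with $\nu$ in place of $\mu$. The angular enlargement is $O(\nu/R)=O(\theta_0^2)$, so it preserves the separation.

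Translation in frequency does not change the modulus of a function. We may thus apply Theorem~\ref{thm:bil}, rescaled to radius $\tau$, to each pair of translates. Integrating over the translates and using the Cauchy--Schwarz inequality, we get
\[
\|G_tG_t'\|_{L^{p'}(\R^3)}\lesssim R^{\frac3p-1}\theta^{\frac4p-2}(\mu\nu)^{\frac12}\|G_t\|_{L^2(\R^3)}\|G_t'\|_{L^2(\R^3)}.
\]
Let $\frac1q=\frac12-\frac1p$. The $L^2(\R^3)$-valued function $t\mapsto G_t$ has frequencies of size $O(\mu)$. By Bernstein's inequality, its $L^q$ norm is $\lesssim\mu^{1/p}\|G\|_{L^2(\R^4)}\lesssim\mu^{1/p}\|u_C\|_2$. H\"older's inequality in $t$ now yields
\[
\|u_C\overline{v_{C'}}\|_{p'}\lesssim R^{\frac3p-1}\theta^{\frac4p-2}(\mu\nu)^{\frac12}\mu^{\frac1p}\|u_C\|_2\|v_{C'}\|_2.
\]
By \eqref{eq:overlap} and \eqref{eq:coefficient}, the separated pairs contribute to the left-hand side of \eqref{eq:preB} at most a constant times
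\[
\sum_\theta\theta^{\frac3p-1}R^{\frac2p-1}(\mu\nu)^{\frac12}(\mu\bar\nu)^{\frac1p}\lesssim R^{\frac2p-1}(\mu\nu)^{\frac12}(\mu\bar\nu)^{\frac1p}.
\]
Taking $p$ close to $\frac52$ gives the required bound.

\smallskip
\noindent\emph{Step 3: terminal pairs.} Since $\mu\ge1$, the function $u_C$ has $O(\theta_0^2R^2\mu^2)$ frequencies. By \eqref{eq:bern},
\[
\|u_C\overline{v_{C'}}\|_{5/3}\le\|u_C\|_{10}\|v_{C'}\|_2\lesssim(\theta_0R\mu)^{\frac45}\|u_C\|_2\|v_{C'}\|_2.
\]
We use \eqref{eq:overlap} and \eqref{eq:coefficient} with $p=\frac52$. The contribution of these pairs is
\[
\lesssim(\theta_0R\mu)^{\frac45}\,\theta_0^{\frac35}\Bigl(\frac{\bar\nu}R\Bigr)^{\frac25}\sim R^{-\frac15}(\mu\nu)^{\frac12}(\mu\bar\nu)^{\frac25}\Bigl(\frac{\nu^2}{R\mu}\Bigr)^{\frac1{10}}.
\]
The last factor is at most one, and \eqref{eq:preB} follows.

\smallskip
For general $\mu\le\nu\le R^{1/2}$, we apply \eqref{eq:preB} to $\mu_*$ and $\nu_*$, and obtain
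\begin{equation}\label{eq:B}
N(\mu,\nu)\lessapprox R^{-\frac15}\Bigl(\frac{\mu_*\nu_*}{\mu\nu}\Bigr)^{\frac12}(\mu_*\bar\nu)^{\frac25}=:B\qquad\text{if }\nu\le R^{\frac12}.
\end{equation}

\subsubsection{Interpolation}
Write $\mu=R^x$ and $\nu=R^y$, so that $\sigma-1\le x\le y\le1$. Set $\bar y=\max\{y,\sigma\}$, $z=x+y$ and $x_\pm=\max\{\pm x,0\}$. The bounds $T,H,D,B$ are comparable to $R^{-s}$, where the respective savings $s$ are
\begin{equation}\label{eq:savings}
\begin{aligned}
s_T&=\frac z2,&s_D&=\frac z2+\frac14\min\Bigl\{1-\bar y,\,-\bar y-\frac{3x}2\Bigr\}&&(x\le0),\\
s_H&=-\frac{x+\bar y}2,\quad&s_B&=\frac15-\frac25(x_++\bar y)-\frac{x_-+y_-}2&&(y\le\tfrac12).
\end{aligned}
\end{equation}
We show that one of them is at least $\beta$. We may assume that $s_T<\beta$ and $s_H<\beta$, that is,
\begin{equation}\label{eq:remaining}
z<2\beta,\qquad x+\bar y>-2\beta.
\end{equation}
Recall that $\sigma=6\beta$ and $\frac15=\frac{57}5\beta$.

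Suppose first that $x\ge0$. Then $x<\beta$ and $y<2\beta$, so
\[
s_B>\frac{57}5\beta-\frac{14}5\beta>\beta.
\]

Suppose next that $x<0$ and $y\le\sigma$. By \eqref{eq:remaining}, we have $y\ge x>-8\beta$. Hence
\[
s_B>\frac{57}5\beta-\frac{12}5\beta-8\beta=\beta.
\]

Finally, suppose that $x<0$ and $y>\sigma$. Then $|z|<2\beta$ and $1-y\ge\sigma-z$, which gives
\[
s_D\ge\min\Bigl\{\frac{\sigma+z}4,\ \frac z4-\frac x8\Bigr\},\qquad\frac{\sigma+z}4>\beta.
\]
Thus $s_D\ge\beta$ unless $-x<8\beta-2z$. In the latter case $y=z-x<10\beta<\frac12$, and
\[
s_B=\frac{57}5\beta-\frac25z+\frac9{10}x>\frac{21}5\beta+\frac75z>\frac75\beta.
\]
This proves \eqref{eq:goal}, and with it Theorem~\ref{thm:multiplier}.\qed

\subsection{Spectral consequence of the multiplier estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $1-\beta<\alpha<1$. Fix $\lambda\in\R$, and write $\gamma=e^{2a}$ with $a\in C^\alpha$. Let $\varphi$ be a real Schwartz function with $\widehat\varphi=1$ on the unit ball, and put $\varphi_R=R^4\varphi(R\,\cdot)$. Define
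\[
a_0=a*\varphi_R,\qquad a_1=a-a_0,\qquad g=\nabla a_0,\qquad b=e^{2a_1}-1.
\]
The function $a_0$ is smooth and uniformly bounded. By H\"older continuity,
\begin{equation}\label{eq:mollify}
\|a_1\|_\infty\lesssim R^{-\alpha},\qquad\|g\|_\infty\lesssim R^{1-\alpha},\qquad\|\Delta a_0\|_\infty\lesssim R^{2-\alpha}.
\end{equation}

Let $u\in H^1(\T)$ solve \eqref{eq:fibre} with $F=0$, and set $v=e^{a_0}u\in H^1(\T)$. Then $\gamma\nabla_ku=e^{a_0}(1+b)(\nabla_kv-gv)$, so the equation reads
\[
(\dv_k+\,g\,\cdot\,)\bigl[(1+b)(\nabla_kv-gv)\bigr]=e^{-2a_0}(V-\lambda\rho)v.
\]
Expanding, we find
\begin{align*}
-\Delta_kv={}&\dv_k(b\nabla_kv)-\dv_k(bgv)+bg\cdot\nabla_kv\\
&-\bigl(\Delta a_0+(1+b)|g|^2+e^{-2a_0}(V-\lambda\rho)\bigr)v.
\end{align*}
This has the form \eqref{eq:normal}, with coefficients that do not depend on $k$. By \eqref{eq:mollify},
\[
c_{00}=-R^{-1}\Delta a_0+O(R^{1-2\alpha}),\qquad c_{jj}=Rb=2Ra_1+O(R^{1-2\alpha})\quad(1\le j\le4),
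\]
and all other $c_{ij}$ are $O(R^{1-2\alpha})$, where the errors are measured in $L^\infty$.

The function $R^{\alpha-2}\Delta a_0=R^{-1}\dv(R^{\alpha-1}g)$ is admissible by \eqref{eq:mollify}, and $R^\alpha a_1$ is admissible by Lemma~\ref{lem:adm}(i). Thus each main term is $R^{1-\alpha}$ times an admissible function. We apply Theorem~\ref{thm:multiplier} to the main terms and Lemma~\ref{lem:event}(i) to the errors, and obtain
\[
\E\Bigl[\mathbf 1_\Omega\sum_{i,j}K(c_{ij})\Bigr]\lessapprox R^{(1-\alpha)-\beta}+R^{2(1-\alpha)-\sigma}.
\]
Both exponents are negative. Since $\Prob(\Omega)\ge\frac25$, for large $R$ there is an outcome in $\Omega$ with $\sum_{i,j}K(c_{ij})\le c_1$. For the corresponding $k$, Lemma~\ref{lem:inj} gives $v=0$, and hence $u=0$. Theorem~\ref{thm:thomas} finishes the proof.
\end{proof}

\subsection{Sharpness of the interpolation}\label{sec:sharp}

The estimates $T,H,D,B$ hold for any $\sigma\in(0,1)$. A larger $\sigma$ widens the gap in Lemma~\ref{lem:event}, but leaves fewer directions to average over. Our choice balances these two effects optimally.

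\begin{proposition}
For every $\sigma\in(0,1)$, there is a point $(x,y)$ with $\sigma-1\le x\le y<1$ at which each applicable saving in \eqref{eq:savings} is at most $\beta=\frac1{57}$.
\end{proposition}

\begin{proof}
If $\sigma\le6\beta$, take $x=\sigma-1$ and $y=1-\sigma-2\beta$. Then $y>\frac12$, so $B$ does not apply. Moreover, $s_T=-\beta$, $s_H=\beta$ and $s_D\le\frac14(\sigma-2\beta)\le\beta$.

If $\sigma>6\beta$, take $x=y=\max\{-8\beta,\sigma-1\}$. Then $s_T<0$ and $s_D\le\frac58x-\frac\sigma4<0$. When $x=-8\beta$, we have $s_H<\beta$ and $s_B<\frac15-\frac{12}5\beta-8\beta=\beta$. Otherwise $\sigma>\frac12$, and both $s_H$ and $s_B$ are negative.
\end{proof}

\section{Further consequences: singular potentials}

\begin{proof}[Proof of Corollary~\ref{cor:potential}]
Fix $\lambda\in\R$, and write $F=F_0+F_1$ with $F_0=F*\varphi_R$. For $\gamma=\rho=1$, equation \eqref{eq:fibre} becomes
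\[
-\Delta_ku=-\dv_k(F_1u)+F_1\cdot\nabla_ku-(\dv F_0+V-\lambda)u.
\]
This has the form \eqref{eq:normal}. Its only nonzero coefficients are
\[
c_{00}=-R^{-1}\dv F_0+O(R^{-1}),\qquad c_{0j}=-c_{j0}=(F_1)_j\quad(1\le j\le4).
\]
The function $R^{-1}\dv F_0$ is admissible by definition, and the components of $F_1$ are admissible by Lemma~\ref{lem:adm}(i). Theorem~\ref{thm:multiplier} and Lemma~\ref{lem:event}(i) give
\[
\E\Bigl[\mathbf 1_\Omega\sum_{i,j}K(c_{ij})\Bigr]\lessapprox R^{-\beta}+R^{-\sigma}.
\]
As before, the result follows from Lemma~\ref{lem:inj} and Theorem~\ref{thm:thomas}.
\end{proof}

\end{document}
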